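\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,float}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\X}{\mathbb X}
\newcommand{\sH}{\mathscr H}\newcommand{\sF}{\mathscr F}
\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}\newcommand{\cI}{\mathcal I}
\newcommand{\ba}{\mathbf a}\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\bj}{\mathbf j}\newcommand{\bZ}{\mathbf Z}
\newcommand{\ff}{\mathbf f}\newcommand{\bg}{\mathbf g}
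\newcommand{\one}{\mathbf 1}\newcommand{\ii}{\mathrm i}
\newcommand{\Op}{\operatorname{Op}}\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title[Asymptotic completeness for the Heisenberg ferromagnet]
{Asymptotic completeness at low energy for the Heisenberg ferromagnet with any number of magnons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive commutator is constructed for the quantum Heisenberg ferromagnet on $\Z^d$, $d\geq3$, with arbitrary spin. It yields an energy $\varepsilon_0>0$, depending only on the dimension and the spin, below which every state of the ground state representation is a scattering state of free magnons. The number of magnons is unrestricted and no coupling constant is assumed small. Thus, below $\varepsilon_0$, the ferromagnet is unitarily equivalent to the free Bose gas and magnons do not bind. The conjugate operator is first built for two magnons, by means of the isomorphism between the standard and Molchanov-Vainberg Laplacians. It is then carried over to the spin system so as to commute with spin rotations.
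\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The isotropic quantum ferromagnet of spin $S\in\{\frac12,1,\frac32,\ldots\}$ on $\Z^d$ has the Hamiltonian
\begin{equation}\label{def:H}
H:=\frac1S\sum_{\{x,y\}:\,|x-y|=1}\big(S^2-\mathbf S_x\cdot\mathbf S_y\big),\quad\text{acting in }\ \sH:=\bigoplus_{N\geq0}\sH_N.
\end{equation}
The space $\sH_0$ is spanned by the ground state $\Omega$ with all spins down, and $\sH_N$ is the closed span of the vectors $S^+_{x_1}\cdots S^+_{x_N}\Omega$. Each $\sH_N$ is invariant, and $N$ is called the number of \emph{magnons}. On $\sH_1\simeq\ell^2(\Z^d)$, $H$ is the lattice Laplacian $h$ with symbol $\sum_j(2-2\cos p_j)$. Spin wave theory replaces $H$ by the free Bose gas $H_0:=\dG(h)$ on the symmetric Fock space $\sF=\bigoplus\sF_N$ over $\ell^2(\Z^d)$, whose vacuum we denote $\Omega_0$. The two systems are compared through
\begin{equation}\label{def:wave}
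J\,a^*_{x_1}\cdots a^*_{x_N}\Omega_0:=(2S)^{-N/2}S^+_{x_1}\cdots S^+_{x_N}\Omega,\qquad
W_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{\ii tH}Je^{-\ii tH_0}.
\end{equation}

That long spin waves interact weakly goes back to Dyson \cite{Dy}. For the free energy in dimension $3$ the approximation was justified by Correggi, Giuliani and Seiringer \cite{CGS}. On the dynamical side, the wave operators were constructed by Hepp \cite{He} in 1972, and the problem since then has been their completeness. It is solved for the spin $\frac12$ chain thanks to the Bethe ansatz \cite{Th}, \cite{BT}. In higher dimension, Graf and Schenker \cite{GS} solved it for two magnons. We know of no published completeness result for $d\geq2$ and $N\geq3$.

The general $N$-body theory does not cover this model. The proofs of asymptotic completeness in \cite{SS} and \cite{Gr} depend on a quadratic kinetic energy, and for other dispersion relations even the Mourre estimate of \cite{Ge} needs assumptions on the subsystems. Perturbative proofs exist at weak coupling, see \cite{IO} for fixed $N$, and \cite{BM} for fermions uniformly in $N$, but \eqref{def:H} has no coupling constant. Recent articles on three particles on a lattice, such as \cite{AETD} and \cite{Lak}, concern the discrete spectrum.

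Magnons have no gap, so a bound on the energy does not bound $N$, see Example \ref{ex:many}. The question addressed here is therefore: Is there a \emph{fixed} energy below which the whole ferromagnet consists of asymptotically free magnons? We answer it for every spin and every $d\geq3$. Write $E_\varepsilon(\cdot)$ for the spectral projection onto $[0,\varepsilon]$.

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $S\in\{\frac12,1,\frac32,\ldots\}$. There is $\varepsilon_0=\varepsilon_0(d,S)>0$ such that $W_+$ and $W_-$ are unitary from $E_{\varepsilon_0}(H_0)\sF$ onto $E_{\varepsilon_0}(H)\sH$. In particular, at energies in $[0,\varepsilon_0]$,
\begin{enumerate}
\item $H$ is unitarily equivalent to $H_0$, and the scattering operator $W_+^*W_-$ is unitary,
\item the spectrum of $H$ on $\Omega^\perp$ is purely absolutely continuous.
\end{enumerate}
\end{theorem}

Denote $H_N(p)$ the fiber of $H|_{\sH_N}$ at total momentum $p$. The proof also gives:

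\begin{corollary}\label{cor:bound}
Let $d$, $S$, $\varepsilon_0$ be as above. For all $N\geq2$ and all $p$, $H_N(p)$ has no eigenvalue in $[0,\varepsilon_0)$.
\end{corollary}

\begin{table}[H]
\begin{tabular}{c|c|c|c}
 & dimension & magnons & energies\\ \hline
\cite{Th}, \cite{BT} ($S=\frac12$) & $d=1$ & all $N$ & all, with bound states\\
\cite{GS} & $d\geq1$ & $N=2$ & all, with bound states\\ \hline\hline
Theorem \ref{thm:main} & $d\geq3$ & all $N$ & $[0,\varepsilon_0]$, independent of $N$
\end{tabular}
\caption{Asymptotic completeness for the ferromagnet.}
\end{table}

The two-magnon construction uses the second of two ideas from the work of Gol\'enia and Mandich \cite{GM} on one-body lattice operators. They consider potentials which oscillate, but are nearly invariant under a subgroup of the translations. Their first idea is to assemble the conjugate operator only from shifts in that subgroup. It then commutes with every exactly invariant background, and the commutator contains only finite differences of the potential. Their second idea is to move conjugate operators through the isomorphism between the standard and Molchanov-Vainberg Laplacians in dimension $2$.

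We apply the isomorphism to the pair of coordinates $(x_j,x_j')$ of two magnons, for each $j$. This produces a bounded conjugate operator $A$ whose commutator is a sum of squares. The step that makes the result uniform in $N$ resembles their first idea. The troublesome background is here a large crowd of very slow magnons. It costs almost no energy, and on any box of moderate size it looks like a rotated ground state. The ordinary second quantization of $A$ is sensitive to this rotation, and the energy does not control the resulting error. We assemble the many-body conjugate operator $\mathbb A$ only from permutations of sites, which fix every rotated ground state. Its commutator then involves only \emph{singlets}, which are the finite differences of the magnetization. On a length scale $L$, the positive term has size $L^{-3}$ and the errors have size $L^{-7/2}$. An inequality of Caccioppoli type allows the first to absorb the second at low energy.

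Some comments are in order. Conjugate operators made from a convex function of the distance between two particles are due to Lavine \cite{Lav}; they underlie the interaction Morawetz estimate of \cite{CKSTT}. Estimating a rotation invariant operator in a box on its lowest weight vectors is a device used in \cite{CGS}. Our path arguments are those of \cite{DS}, and the last step is Kato's theory of smooth operators \cite{Ka}.

Neither restriction in Theorem \ref{thm:main} can simply be dropped, because magnons bind at high energy, and also at low energy when $d\leq2$, see Section \ref{sec:ex}. We do not prove multichannel completeness in those regimes, and our $\varepsilon_0$ is not optimized.

Section \ref{sec:reg} contains the estimates on states of low energy. The two-magnon conjugate operator is built in Section \ref{sec:two} and transposed to the spin system in Section \ref{sec:lift}. Section \ref{sec:mor} proves the main space-time estimate, and Section \ref{sec:ac} derives Theorem \ref{thm:main} and Corollary \ref{cor:bound} from it. Examples are in Section \ref{sec:ex}, and a calculus lemma is in Appendix \ref{app}.

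\medskip
\noindent\textbf{Notation:} $\langle x\rangle:=\sqrt{1+|x|^2}$, $\psi_t:=e^{-\ii tH}\psi$, and $\operatorname{Re}Y:=(Y+Y^*)/2$. For an operator $\cE\geq0$, $Y=O(\cE)$ means $|\langle\psi,Y\psi\rangle|\leq C\langle\psi,\cE\psi\rangle$ for all $\psi$. Constants $C$ depend only on $d$, $S$ and on choices made once and for all. Any other dependence is shown by a subscript.

\section{Singlets and regularity of the states of low energy}\label{sec:reg}

\subsection{Reduction to spin $\frac12$.}
Let $\X:=\Z^d\times\{1,\ldots,2S\}$. Two \emph{sites} $a,b\in\X$ form an edge $e$, written $a\sim b$, if their positions in $\Z^d$ are nearest neighbors. Functions on $\Z^d$ are viewed as functions on $\X$, and $a-b$ is the difference of the positions. Place a spin $\frac12$ on every site. Let $T_{ab}$ exchange the spins at $a$ and $b$, and let $P_{ab}:=(1-T_{ab})/2$ be the projection on their singlet. Then \eqref{def:H} is the restriction of
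\[
H=S^{-1}\sum_eP_e
\]
to the vectors symmetric in each column $\{x\}\times\{1,\ldots,2S\}$. From now on $\sH$ is the larger space, with orthonormal basis indexed by the finite subsets of $\X$. These are called configurations, and their elements particles. The one-particle operator $h$ is as before on functions constant on columns, and equals $2d$ on their orthogonal complement.

Let $c_a$ remove a particle at $a$, $n_a:=c_a^*c_a$, and $c(g):=\sum g(a)c_a$ for real $g$. From $1-T_{ab}=n_a+n_b-2n_an_b-c_a^*c_b-c_b^*c_a$ one gets
\begin{equation}\label{eq:motion}
[c(g),H]=c(hg)+R(g),\qquad R(g):=S^{-1}\sum_{a}\sum_{b\sim a}\big(g(a)-g(b)\big)n_ac_b.
\end{equation}
On vectors with $k\geq1$ particles,
\begin{equation}\label{eq:basic}
\|H\|\leq Ck,\qquad\|c(g)\|\leq\sqrt k\,\|g\|_2,\qquad\|R(g)\|\leq C(k-1)\max_{a\sim b}|g(a)-g(b)|.
\end{equation}
The last bound is Schur's test: every row and column of $R(g)$ has at most $C(k-1)$ terms, since $a$ is occupied both before and after.

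\subsection{Invariant operators: Definitions and properties.}
For finite $Q\subset\X$ let $\sH_Q:=(\C^2)^{\otimes Q}$. An operator is \emph{invariant on $Q$} if it acts on the factor $\sH_Q$ and commutes with the total spin of $Q$. Linear combinations of permutations of $Q$ are invariant. Define the operator $k_Q$ by writing the total spin quantum number of $Q$ as $|Q|/2-k_Q$. It commutes with $N_Q:=\sum_{a\in Q}n_a$, and $0\leq k_Q\leq\min(N_Q,|Q|/2)$. For a tuple $\ba=(a_1,b_1,\ldots,a_j,b_j)$ set $P_\ba:=P_{a_1b_1}\cdots P_{a_jb_j}$. The sites of such a tuple are always assumed distinct.

\begin{Lemma}\label{lem:inv}
\begin{enumerate}
\item Let $Y$ be invariant on $Q$. Any bound on $\|Y\|$, or lower bound on $Y$, that holds on the $k$-particle subspace of $\sH_Q$ holds on the eigenspace $\{k_Q=k\}$.
\item One has $\displaystyle\sum_{\ba\in Q^{2j}}P_\ba=\prod_{i=0}^{j-1}(k_Q-i)(|Q|+1-k_Q-i)$.
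\item For distinct $a,b,z$, one has $P_{ab}P_{az}P_{ab}=\frac14P_{ab}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On $\{k_Q=k\}$, $Y$ is a direct sum of copies of its restriction to the lowest weight vectors, and these have $k$ particles. This gives (1). For $j=1$, (2) is the formula for the Casimir operator. Induction applies because $k_Q=1+k_{Q\setminus\{a,b\}}$ on the range of $P_{ab}$. On three sites $k_Q\leq1$, so by (1) it is enough to check (3) on one-particle vectors, where it is immediate.
\end{proof}

\subsection{Collision operators: Application.}\leavevmode

\noindent\underline{\textbf{Assumption:}} Up to Section \ref{sec:mor} inclusive, $L$ is a large even integer, $\Lambda\geq1$, and $\ell:=\Lambda L$. Infinite sums of operators are restricted to one sector $\sH_N$. No constant depends on $L$ or $N$.

For $j\geq2$ and functions $\varphi_i\geq0$ on $\Z^d$ put
\[
\cW[\varphi_1,\ldots,\varphi_j]:=\sum_{\ba\in\X^{2j}}\Big\langle\frac{a_1-a_2}{\ell}\Big\rangle^{-7/2}\prod_{i=1}^j\varphi_i(a_i-b_i)\;P_\ba.
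\]
This counts $j$ singlets, of which the first two are near each other. Fix $\varphi_i(x):=\ell^{-d}\langle x/\ell\rangle^{-\nu_i}$, with $(\nu_1,\nu_2,\nu_3,\nu_4):=(10d,10d,30d,60d)$, and define
\begin{gather*}
\cW_j:=\cW[\varphi_1,\ldots,\varphi_j],\qquad\cW:=\cW_2+\cW_3+\cW_4,\\
\cV:=\cW[\tilde\varphi,\varphi_2],\qquad\text{where }\ \tilde\varphi(x):=L^{-d}\one_{|x|_\infty\leq L}+\varphi_1(x)\one_{|x|>\Lambda\ell}.
\end{gather*}
In $\cV$ the first singlet is much shorter or much longer than $\ell$. These operators are bounded on $\sH_N$, since $P_{ab}\leq n_a+n_b$. Given $t_0<\infty$ and $Y\geq0$, let
\[
\cK(Y):=\sup\Big\{\int_{-t_0}^{t_0}\langle\psi_t,Y\psi_t\rangle\,dt:\ \psi\in E_{\ell^{-2}}(H)\sH_N,\ \|\psi\|\leq1\Big\}.
\]
$\cK$ is monotone and subadditive. The constants below do not depend on $t_0$.

\begin{Lemma}\label{lem:cacc}
For $j=2,3$, $\cK\big(\sum_eP_e\cW_jP_e\big)\leq C\ell^{-2}\cK(\cW_j)$.
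\end{Lemma}

\begin{proof}
Write $\cW_j=\sum\rho(\ba)P_\ba$, and let $e\ba$ be the image of $\ba$ by the transposition $e$. Summing the identity $P_e\cW_jP_e=\operatorname{Re}(\cW_jP_e)+\frac14(T_e\cW_jT_e-\cW_j)$ gives
\[
\sum_eP_e\cW_jP_e=S\operatorname{Re}(\cW_jH)+\frac14\sum_\ba\Big(\sum_e\big(\rho(e\ba)-\rho(\ba)\big)\Big)P_\ba.
\]
The weight $\rho$ is a smooth function of the $2j$ positions, with second derivatives $O(\ell^{-2}\rho)$. The inner sum is $2S$ times its discrete Laplacian, plus one mixed second difference for each edge joining two sites of $\ba$. Hence the last term is at most $C\ell^{-2}\cW_j$. For the first term use the Cauchy-Schwarz inequality, noting that $\ell^2H\psi$ is admissible in the definition of $\cK$ whenever $\psi$ is.
\end{proof}

\begin{proposition}\label{prop:reg}
$\cK(\cW)\leq C\,\cK(\cW_2)$ and $\cK(\cV)\leq C\Lambda^{-2}\cK(\cW_2)$.
\end{proposition}

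\begin{proof}
Given a simple path from $a$ to $b$, $T_{ab}$ is a product of transpositions of its edges, each used at most twice. Telescoping,
\begin{equation}\label{eq:path}
P_{ab}=\sum_i\pi_iP_{e_i},
\end{equation}
where $\pi_i$ permutes the sites of the path. Choose reference paths of length at most $C\langle a-b\rangle$, covariantly under translations. An edge lies on at most $C\langle x\rangle$ of those with $a-b=x$. If $\pi$ moves no site further than $C\langle x\rangle$, Peetre's inequality gives $\pi^*\cW_j\pi\leq C\langle x/\ell\rangle^{\mu_j}\cW_j$, with $\mu_j:=4+\nu_1+\ldots+\nu_j$. So \eqref{eq:path} and the Cauchy-Schwarz inequality yield
\[
\sum_{a-b=x}P_{ab}\cW_jP_{ab}\leq C\langle x\rangle^2\langle x/\ell\rangle^{\mu_j}\sum_eP_e\cW_jP_e.
\]
Since $\nu_{j+1}>d+2+\mu_j$ for $j=2,3$, we obtain
\[
\cW_{j+1}\leq\sum_{a\neq b}\varphi_{j+1}(a-b)P_{ab}\cW_jP_{ab}\leq C\ell^2\sum_eP_e\cW_jP_e.
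\]
With Lemma \ref{lem:cacc} this proves the first bound.

Next let $\cV_1:=\cW[\one_{|x|=1},\varphi_2]$. In $P_{ab}\cW_2P_{ab}$ keep only the tuples $(a,z,a_2,b_2)$ that avoid $b$. Apply Lemma \ref{lem:inv}(3) and sum over $z$. This shows that $\cV_1\leq C\sum_eP_e\cW_2P_e$, whence $\cK(\cV_1)\leq C\ell^{-2}\cK(\cW_2)$.

Consider the sites within sup-distance $1$ of the reference path from $a_1$ to $b_1$. This tube is a chain of overlapping cubes of side $3$, and since $d\geq3$ it stays connected when the two sites $a_2,b_2$ are deleted. Use \eqref{eq:path} along a path in what remains. We get $P_{a_1b_1}P_{a_2b_2}\leq C\langle a_1-b_1\rangle\sum_eP_eP_{a_2b_2}$, where $e$ runs over the edges of the tube that avoid $a_2,b_2$. Summing,
\[
\cV\leq C\sum_x\tilde\varphi(x)\langle x\rangle^2\langle x/\ell\rangle^{7/2}\;\cV_1\leq CL^2\,\cV_1.
\]
The second bound follows.
\end{proof}

\section{Positive commutator for two free magnons via the Molchanov-Vainberg Laplacian}\label{sec:two}

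Points of $\Z^{2d}$ are written $\bx=(x,x')$. Let $h_2:=h\otimes1+1\otimes h$ on $\ell^2(\Z^{2d})$, and
\[
w(\bx):=\big\langle(x-x')/L\big\rangle^{-7/2},\qquad
\|G\|_\nu:=\sum_\bz(1+|\bz|)^\nu\sup_\bx|G(\bx,\bx+\bz)|.
\]
The kernels with $\|G\|_\nu<\infty$ form a Banach $*$-algebra. They act on bounded functions, in particular on the constant $1$. This Section is devoted to the following statement.

\begin{theorem}\label{thm:two}
Let $d\geq3$ and fix $\nu\geq0$. There are $c_0>0$ and an integer $q$ such that, for all large $L$, there exist $A=A^*$ and $G_0,\ldots,G_q$ with $\|A\|_\nu,\|G_i\|_\nu\leq C$ and
\[
[h_2,\ii A]=L^{-3}wG_0+L^{-1}\sum_{i=1}^qG_i^*G_i,\qquad|A1|\leq C/L,\qquad|G_01-c_0|\leq C/L.
\]
\end{theorem}

\subsection{Definition of the isomorphism and of the conjugate operator.}
Let $\iota\delta_{(x,x')}:=\delta_{(x+x',x-x')}$, an isometry of $\ell^2(\Z^{2d})$. Call the new variables $(m,r)$ and their Fourier duals $(\theta,\xi)$. As in \cite[Section 5]{GM},
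\[
\iota\,h_2=\hat h\,\iota,\qquad\hat h:=4d-4\sum_{j=1}^d\cos\theta_j\cos\xi_j.
\]
Each term of the sum is the Molchanov-Vainberg Laplacian of a plane $(m_j,r_j)$. Let $\chi(\theta,\xi)$ be a smooth real Fourier multiplier supported in $(-1,1)^{2d}$, with $\chi(0)=1$. Let $\beta_j(\theta)>0$ be smooth, periodic, and equal to $2\cos\theta_j$ for $|\theta_j|\leq1$. In this Section $s,t$ run over the vectors $\pm e_j$. Put $\beta_{\pm e_j}:=\beta_j$, $(\tau_su)(r):=u(r+s)$, $\nabla_s:=\tau_s-1$, and
\[
h_\beta:=4d-\sum_s\beta_s\tau_s,\qquad\Delta_\beta:=\sum_s\beta_s\nabla_s.
\]
Then $\hat h\chi=h_\beta\chi$. With the function $\alpha$ of Lemma \ref{lem:alpha}, define
\begin{equation}\label{def:A}
A:=\iota^*\chi\,[h_\beta,\ii\Phi]\,\chi\iota,\qquad\Phi(r,\theta):=L\alpha(y),\qquad y_j:=\frac{r_j}{L\sqrt{\beta_j(\theta)}}.
\end{equation}
Were $\alpha(y)$ equal to $|y|^2$, the inner commutator would be a multiple of the operator $A_{\kappa=1}$ of \cite{GM} in the variable $r$. Our $\alpha$ grows linearly, which makes $A$ bounded.

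Say that a function of $(r,\theta)$ has \emph{order} $\mu$ if it and all its $\theta$-derivatives are $O(\langle r/L\rangle^\mu)$, uniformly in $L$. A symbol of order $\mu$ in $y$ has order $\mu$. By Peetre's inequality, a product of such functions and of smooth Fourier multipliers is bounded in $\|\cdot\|_\nu$, provided the sum of the orders is at most $0$.

\subsection{Proof of Theorem \ref{thm:two}.}
One has $[h_\beta,\Phi]=-\sum_s\beta_s(\nabla_s\Phi)\tau_s$, so $\|A\|_\nu\leq C$. The function $\iota1=\prod_j\frac12(1+(-1)^{m_j+r_j})$ satisfies $\chi\iota1=2^{-d}$. Also $[h_\beta,\Phi]1=-\Delta_\beta\Phi|_{\theta=0}=O(1/L)$. Hence $|A1|\leq C/L$.

Next, $[h_2,\ii A]=\iota^*\chi B\chi\iota$, where
\[
B:=-[h_\beta,[h_\beta,\Phi]]=-\sum_{s,t}\beta_s\beta_t(\nabla_s\nabla_t\Phi)\tau_{s+t}.
\]
Since $(\nabla_{-s}\nabla_{-t}\Phi)(r+s+t)=(\nabla_s\nabla_t\Phi)(r)$, at fixed $\theta$ we have
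\[
\langle u,Bu\rangle=\frac12\sum_{r,s,t}\beta_s\beta_t(\nabla_s\nabla_t\Phi)(r-s)\,|u(r+t)-u(r-s)|^2-\sum_r(\Delta_\beta^2\Phi)(r)|u(r)|^2.
\]
By Taylor's formula, replace $(\nabla_s\nabla_t\Phi)(r-s)$ by the Hessian $\Phi''(r)[s,t]$ plus a remainder. In the Hessian part only the cross terms of the square survive, because $\sum_s\beta_ss=0$. With $v_j:=\sqrt{\beta_j}(\tau_{e_j}-\tau_{-e_j})$ this gives
\begin{equation}\label{eq:B}
B=L^{-1}\sum_{i,j}v_i^*\,\partial_i\partial_j\alpha(y)\,v_j+L^{-2}\sum_{s,t}(\tau_t-\tau_{-s})^*\epsilon_{st}(\tau_t-\tau_{-s})+L^{-3}\big(\lambda_3(y)+L^{-1}\epsilon\big).
\end{equation}
Here $\lambda_3:=-\Delta^2\alpha$, and $\epsilon_{st}$, $\epsilon$ are real, of orders $-2$ and $-4$. By Lemma \ref{lem:alpha} the first sum equals
\[
\sum_{i<j}(y_iv_j-y_jv_i)^*\lambda_1(y_iv_j-y_jv_i)+\sum_jv_j^*\lambda_2v_j.
\]
The terms with $\lambda_1$ are squares, and $\lambda_1^{1/2}y_i$ has order $-1/2$.

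On the support of $\chi$, $\tau_{\pm e_j}-1$ is a smooth multiple of $v_j$. Moreover $\lambda_2^{-1/2}$ has order $3/4$, and $3/4-2+3/4<0$. So, between the cutoffs $\chi$, the terms of \eqref{eq:B} containing $\lambda_2$ and $\epsilon_{st}$ add up to
\[
L^{-1}\,v^*\lambda_2^{1/2}\,(1+L^{-1}K)\,\lambda_2^{1/2}v,
\]
where $K$ is a self-adjoint $d\times d$ matrix of operators bounded in $\|\cdot\|_\nu$. For large $L$ the binomial series gives a self-adjoint square root of $1+L^{-1}K$, bounded in the same norm.

For small $c_1>0$ and large $L$, the function $\lambda_3+L^{-1}\epsilon-c_1\langle r/L\rangle^{-7/2}$ is at least $\lambda_3/2$, and it and its $\theta$-derivatives are $O(\lambda_3)$. Thus its square root has order $0$. Altogether,
\[
\chi B\chi=c_1L^{-3}\chi\langle r/L\rangle^{-7/2}\chi+L^{-1}\sum_i\hat G_i^*\hat G_i,\qquad\|\hat G_i\|_\nu\leq C.
\]
Compress by $\iota$, and insert $1=\sum_{u\in\{0,1\}^d}\tau_u^*\iota\iota^*\tau_u$ between $\hat G_i^*$ and $\hat G_i$. This is the stated identity, with $G_0:=c_1w^{-1}\iota^*\chi\langle r/L\rangle^{-7/2}\chi\iota$. Finally $\chi\langle r/L\rangle^{-7/2}=\langle r/L\rangle^{-7/2}(1+O(1/L))$ as functions, so $G_01=2^{-d}c_1+O(1/L)$. \qed

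\section{Transposing the conjugate operator to the spin system}\label{sec:lift}

We now turn $A$ into a combination of permutations of sites, and estimate what is lost in the process.

\subsection{One-magnon families: Definitions and properties.}
A \emph{cell} is a translate of $\{0,\ldots,L-1\}^d\times\{1,\ldots,2S\}$ by an element of $L\Z^d$. A \emph{region} is a union of at most $10^d$ cells, not necessarily adjacent. For regions $Q,Q'$, write $k=k_Q$, $k'=k_{Q'}$, $\bar k=k_{Q\cup Q'}$, and set
\[
\big(\cS,\cE\big)(Q,Q'):=
\begin{cases}
\big(\,kk',\ \ k^2(k-1)k'+kk'^2(k'-1)\,\big),&Q\cap Q'=\emptyset,\\
\big(\,\bar k(\bar k-1),\ \ \bar k^3(\bar k-1)\,\big),&Q\cap Q'\neq\emptyset.
\end{cases}
\]

A \emph{family} on $Q$ is a collection $X=(X_\sigma)$, indexed by the sets $\sigma\subset Q$ with $|\sigma|\leq4$, such that $X_\sigma$ is invariant on $\sigma$, annihilates the empty configuration, and satisfies $\|X_\sigma\|\leq CL^{-d(|\sigma|-1)}$. The sum $\sum X_\sigma$ is also denoted $X$. Let $o_\sigma$ be the matrix of $X_\sigma$ on one-particle vectors, and call $o:=\sum o_\sigma$ the \emph{symbol} of $X$. Define
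\begin{gather*}
\no{XX'}\;:=\sum_{\sigma\cap\sigma'=\emptyset}X_\sigma X'_{\sigma'},\qquad\dG(o):=\sum o(a,b)c_a^*c_b,\\
\dG(o,o'):=\sum o(a,b)o'(a',b')c_a^*c_{a'}^*c_{b'}c_b.
\end{gather*}

We use the following form of Schur's test. Let $|U|\leq CL^d$. For $\sigma\subset U$ with $|\sigma|\leq8$, let $Y_\sigma$ act on $\sH_\sigma$, conserve the number of particles, and vanish when $\sigma$ holds fewer than $j$ of them. Then on $k$-particle vectors
\begin{equation}\label{eq:schur}
\|Y_\sigma\|\leq\eta L^{-d(|\sigma|-j)}\ \text{ for all }\sigma\quad\Longrightarrow\quad\Big\|\sum_\sigma Y_\sigma\Big\|\leq C\eta\binom kj.
\end{equation}
Indeed at most $C\binom kjL^{d(n-j)}$ sets of cardinality $n$ contain $j$ particles of a given configuration.

\begin{Lemma}\label{lem:boson}
Let $X,X'$ be families on $Q,Q'$ with symbols $o,o'$. On $k$-particle vectors,
\begin{align*}
\|X\|&\leq Ck,&\|X-\dG(o)\|&\leq CL^{-d}k(k-1),\\
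\|\no{XX'}\|&\leq Ck(k-1),&\|\no{XX'}-\dG(o,o')\|&\leq CL^{-d}k^2(k-1).
\end{align*}
\end{Lemma}

\begin{proof}
The bounds on the left are \eqref{eq:schur} with $\eta=C$ and $j=1,2$. For those on the right take $\eta=CL^{-d}$. The operator $X_\sigma-\dG(o_\sigma)$ vanishes on fewer than $2$ particles, which gives the first. If $\sigma\cap\sigma'=\emptyset$, then $X_\sigma X'_{\sigma'}-\dG(o_\sigma,o'_{\sigma'})$ vanishes on fewer than $3$ particles, and \eqref{eq:schur} applies with $j=3$. There remain the terms $\dG(o_\sigma,o'_{\sigma'})$ with $\sigma\cap\sigma'\neq\emptyset$. For these $|\sigma\cup\sigma'|\leq|\sigma|+|\sigma'|-1$, and \eqref{eq:schur} applies with $j=2$.
\end{proof}

Invariance now replaces the number of particles by the smaller quantity $k_Q$.

\begin{Lemma}\label{lem:fam}
In the setting of Lemma \ref{lem:boson}, with $\cS=\cS(Q,Q')$ and $\cE=\cE(Q,Q')$:
\begin{enumerate}
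\item $\no{XX'}=O(\cS)$.
\item If $o=0$ or $o'=0$, then $\no{XX'}=O(L^{-d}\cE)$.
\item If all $X_\sigma,X'_\sigma$ are self-adjoint and $o,o'\geq0$, then $\no{XX'}\geq-CL^{-d}\cE$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $Q$ meets $Q'$, apply Lemma \ref{lem:inv}(1) on $Q\cup Q'$ and the second line of Lemma \ref{lem:boson}. For (3), note that $\dG(o,o')\geq0$. If $Q\cap Q'=\emptyset$, then $\no{XX'}=X\otimes X'$. Apply Lemma \ref{lem:inv}(1) and the first line of Lemma \ref{lem:boson} to each factor. In case (3) this gives $-CL^{-d}k_Q(k_Q-1)\leq X\leq Ck_Q$, and likewise for $X'$. All these operators commute, and the bound follows.
\end{proof}

\subsection{Invariant substitutes for the boson operators.}
An \emph{atom} is a real function $f$ on $\Z^d$, supported in a region, such that
\[
\sum f=0,\qquad|f|\leq CL^{-d/2},\qquad\max_{a\sim b}|f(a)-f(b)|\leq CL^{-1-d/2}.
\]
For a pair $\zeta=(z,\tilde z)$ of distinct sites, and any site $b$, let $\gamma_{\zeta b}:=\sqrt2\,P_{z\tilde z}(1-T_{bz})$, with an extra factor $\frac12$ if $b=\tilde z$. On one-particle vectors, $\gamma_{\zeta b}=2^{-1/2}|\delta_{\tilde z}-\delta_z\rangle\langle\delta_b-\delta_z|$. For a cell $Z$ and atoms $f,g$ define
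\[
X_Z(f,g):=\mathbb E_\zeta\sum_{a,b}f(a)g(b)\,\gam_{\zeta a}^*\gamma_{\zeta b},
\]
where $\mathbb E_\zeta$ averages over the pairs in $Z$. Assigning each term to the set $\{z,\tilde z,a,b\}$ makes this a family. Its symbol is $|f\rangle\langle g|$, because $f$ and $g$ have mean zero. For $\bZ=(Z,Z')$, $\ff=f\otimes f'$ and $\bg=g\otimes g'$, put
\[
\Gamma_\bZ(\ff,\bg):=\no{X_Z(f,g)X_{Z'}(f',g')},\qquad
\big(F_\bZ(\bg)\psi\big)(\zeta,\zeta'):=\sideset{}{'}\sum_{b,b'}g(b)g'(b')\,\gamma_{\zeta b}\gamma_{\zeta'b'}\psi.
\]
The prime requires $\{z,\tilde z,b\}$ and $\{z',\tilde z',b'\}$ to be disjoint. We regard $F_\bZ(\bg)\psi$ as an element of the $\sH$-valued $L^2$ space of the average over $\zeta$ in $Z$ and $\zeta'$ in $Z'$. Both expressions extend linearly in $\ff$ and $\bg$.

\begin{Lemma}\label{lem:atoms}
Let the region $Q$ contain the cells $Z,\tilde Z$, the supports of $f,g$, and the sites adjacent to these supports. Let $Q'$ do the same for the primed objects. Then
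\begin{enumerate}
\item $\Gamma_\bZ(\ff,\bg)=O(\cS)$,
\item $\Gamma_\bZ(\ff,\bg)-\Gamma_{\tilde\bZ}(\ff,\bg)$ and $\Gamma_\bZ(\ff,\bg)-F_{\tilde\bZ}(\ff)^*F_{\tilde\bZ}(\bg)$ are $O(L^{-d}\cE)$,
\item $[H,\Gamma_\bZ(\ff,\bg)]-\Gamma_\bZ(h_2\ff,\bg)+\Gamma_\bZ(\ff,h_2\bg)=O(L^{-1-d/2}\cE)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Point (1) and the first part of (2) follow from Lemma \ref{lem:fam}. The difference $F_\bZ(\ff)^*F_\bZ(\bg)-\Gamma_\bZ(\ff,\bg)$ consists of the terms $(\gamma_{\zeta a}\gamma_{\zeta'a'})^*\gamma_{\zeta b}\gamma_{\zeta'b'}$ in which $a=b'$ or $b=a'$. There are none if $Q\cap Q'=\emptyset$. Otherwise, each has a coefficient $O(L^{-6d})$, is invariant on at most $7$ sites, and vanishes on fewer than $2$ particles. Apply \eqref{eq:schur} with $j=2$, $\eta=CL^{-d}$, and Lemma \ref{lem:inv}(1).

For (3), suppose first that $Q$ meets $Q'$, and let $U:=Q\cup Q'$. The sites adjacent to $Z$ and $Z'$ are needed in this proof as well; whenever (3) is stated or used, $Q$ and $Q'$ are understood to contain them too. Then only the edges inside $U$ contribute to the commutator, so the left side of (3) is invariant on $U$. Work on the $k$-particle subspace of $\sH_U$, where everything vanishes for $k\leq1$. By Lemma \ref{lem:boson} we may replace each $\Gamma_\bZ$ by the corresponding product $c(f)^*c(f')^*c(g')c(g)$, at a total cost of $CL^{-d}k^3(k-1)$. By \eqref{eq:motion}, what is left is a sum of four products, each with one factor $R$ or $R^*$. By \eqref{eq:basic} their norm is at most $CL^{-1-d/2}k^{5/2}$. Lemma \ref{lem:inv}(1) concludes.

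If $Q\cap Q'=\emptyset$, the same argument on $Q$ alone shows that $[H,X_Z(f,g)]-X_Z(hf,g)+X_Z(f,hg)$ has norm at most $CL^{-1-d/2}k^2(k-1)$ on $\{k_Q=k\}$. Now apply the Leibniz rule to the tensor product.
\end{proof}

\begin{Lemma}\label{lem:sum}
There is $\nu_0=\nu_0(d)\geq2d$ with the following property. Let $n\geq1$, and let $\bx=(x,x')$ run over a coset of $L\Z^{2d}$. For each $\bx$, let $Q,Q'$ be regions lying within distance $nL$ of $x,x'$ respectively, and put $(\cS_\bx,\cE_\bx):=(\cS,\cE)(Q,Q')$. Then
\[
\sum_\bx\big(\cE_\bx+w(\bx)\cS_\bx\big)\leq C_\Lambda n^{\nu_0}\cW,\qquad\sum_\bx\cS_\bx\leq Cn^{2d}N^2.
\]
\end{Lemma}

\begin{proof}
Since $k_Q\leq|Q|/2$, Lemma \ref{lem:inv}(2) gives, for $j\leq4$,
\[
k_Q(k_Q-1)\cdots(k_Q-j+1)\leq CL^{-dj}\sum_{\ba\in Q^{2j}}P_\ba.
\]
So $\cE_\bx$ is bounded by a sum of terms $CL^{-dj}P_\ba$ with $2\leq j\leq4$ and all $|a_i-b_i|\leq CnL$. In each term two of the singlets lie in the same region, or in $Q\cup Q'$ if the regions meet. Listing these two first, $|a_1-a_2|\leq CnL$. The coefficient of such a $P_\ba$ in $\cW_j$ is at least $C_\Lambda^{-1}L^{-dj}$ times a fixed negative power of $n$. Each tuple arises from at most $Cn^{2d}$ points $\bx$, as it has sites within $CnL$ of both $x$ and $x'$. For $\cS_\bx$ argue likewise with $j=2$, using $w(\bx)\leq Cn^{7/2}\langle(a_1-a_2)/\ell\rangle^{-7/2}$. The last bound follows from $k_Q\leq N_Q$.
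\end{proof}

\subsection{The quantization map: Application.}
Fix $0\leq\phi\in C_c^\infty((0,\frac12)^d)$, not identically zero. Define
\[
\phi_x:=L^{-d/2}\phi\big((\cdot-x)/L\big),\qquad f_{x,j}:=L(\phi_{x+e_j}-\phi_x),\qquad\ff_{\bx,\bj}:=f_{x,j}\otimes f_{x',j'},
\]
where $\bj=(j,j')\in\{1,\ldots,d\}^2$. Both $f_{x,j}$ and $L(f_{x+e_i,j}-f_{x,j})$ are atoms. Let $\bZ(\bx)$ be the pair of cells containing $x$ and $x'$, and set
\begin{equation}\label{def:Op}
\Op(G):=L^{-2d}\sum_{\bj}\sum_{\bx,\by}G(\bx,\by)\,\Gamma_{\bZ(\bx)}(\ff_{\bx,\bj},\ff_{\by,\bj}).
\end{equation}
From now on $\nu:=\nu_0+1$. The operation $L^{-2d}\sum_\bx$ is an average of sums over cosets of $L\Z^{2d}$, so Lemma \ref{lem:sum} applies at fixed $\by-\bx$. In particular, if $\|G\|_\nu\leq C$, then \eqref{def:Op} converges weakly on $\sH_N$ and $\|\Op(G)\|\leq CN^2$.

\begin{proposition}\label{prop:Op}
Let $\|G\|_\nu\leq C$. Then
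\begin{equation}\label{eq:garding}
\operatorname{Re}\Op(G^*G)\geq-C_\Lambda L^{-d}\,\cW.
\end{equation}
If in addition $|G1|\leq C/L$, then
\begin{equation}\label{eq:egorov}
\Op(wG)=O\big(C_\Lambda L^{-1}\cW\big),\qquad[H,\Op(G)]-\Op([h_2,G])=O\big(C_\Lambda L^{-2-d/2}\cW\big).
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $\bj$. All errors are summed by Lemma \ref{lem:sum}; the power $n^{\nu_0}$ is absorbed by $\|G\|_\nu$.

Write $(G^*G)(\bx,\by)=\sum_\bz\overline{G(\bz,\bx)}G(\bz,\by)$. By Lemma \ref{lem:atoms}(2), replacing $\Gamma_{\bZ(\bx)}(\ff_\bx,\ff_\by)$ by $F_{\bZ(\bz)}(\ff_\bx)^*F_{\bZ(\bz)}(\ff_\by)$ costs $O(C_\Lambda L^{-d}\cW)$ in total. For each $\bz$ the sum over $\bx,\by$ is then non-negative. This proves \eqref{eq:garding}.

If $|G1|\leq C/L$, write
\[
\sum_\by G(\bx,\by)\ff_\by=(G1)(\bx)\ff_\bx+\sum_\by G(\bx,\by)(\ff_\by-\ff_\bx).
\]
Each $\ff_\by-\ff_\bx$ is $L^{-1}$ times a sum of $|\by-\bx|_1$ tensor products of atoms. The expressions in Lemma \ref{lem:atoms}(1) and (3) are linear in $\bg$, so we gain a factor $L^{-1}$ in both. This proves the first part of \eqref{eq:egorov}. It also shows that, up to $O(C_\Lambda L^{-2-d/2}\cW)$, the commutator $[H,\Op(G)]$ equals
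\[
L^{-2d}\sum_{\bx,\by}G(\bx,\by)\big(\Gamma_{\bZ(\bx)}(h_2\ff_\bx,\ff_\by)-\Gamma_{\bZ(\bx)}(\ff_\bx,h_2\ff_\by)\big).
\]
By translation invariance $h_2\ff_\bx=\sum_\bz h_2(\bx,\bz)\ff_\bz$. The second term is therefore $-\Op(Gh_2)$. The first becomes $\Op(h_2G)$ once $\bZ(\bx)$ is changed to $\bZ(\bz)$, where $|\bz-\bx|\leq1$. These differ only on a fraction $O(1/L)$ of the cosets. So the change costs $O(C_\Lambda L^{-1-d}\cW)$, and $1+d\geq2+d/2$.
\end{proof}

\section{Positive commutator estimate for the full Hamiltonian, $d\geq3$}\label{sec:mor}

The three preceding Sections combine to show that collisions of singlets are integrable in time.

\begin{theorem}\label{thm:mor}
One can choose $\Lambda$ and $L$, depending only on $d$ and $S$, so that for all $N$ and all $\psi\in E_{\ell^{-2}}(H)\sH_N$,
\[
\int_\R\langle\psi_t,\cW_2\psi_t\rangle\,dt\leq CN^2\|\psi\|^2.
\]
\end{theorem}

Take $A$ from Theorem \ref{thm:two}, and define the conjugate operator $\mathbb A:=\operatorname{Re}\Op(A)$. Apply \eqref{eq:egorov} to $A$ and to $G_0-c_0$, and \eqref{eq:garding} to $G_1,\ldots,G_q$. Since $d\geq3$,
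\begin{equation}\label{eq:comm}
[H,\ii\mathbb A]\geq c_0L^{-3}\Op(w)-C_\Lambda L^{-7/2}\,\cW.
\end{equation}
It remains to compare the self-adjoint operator $\Op(w)$ with $\cW_2$.

\begin{Lemma}\label{lem:lower}
$\cW_2\leq C\,\cV+C_\Lambda\Op(w)+C'_\Lambda L^{-d}\,\cW$, with $C$ independent of $\Lambda$.
\end{Lemma}

\begin{proof}
Let $Y,Z$ be cells with lowest corners $y,z$. Consider the family
\[
X_{YZ}:=L^{-d}\sum_{a\in Y,\ b\in Z,\ a\neq b}P_{ab}.
\]
Its symbol $o_{YZ}$ is the form $\frac12L^{-d}\sum|u(a)-u(b)|^2$. The terms of $\cW_2$ having a singlet longer than $\Lambda\ell$ add up to at most $2\cV$. Thus
\begin{equation}\label{eq:cells}
\cW_2\leq2\cV+C\sum\lambda\,\no{X_{YZ}X_{Y'Z'}},\qquad
\lambda:=L^{2d}\Big\langle\frac{y-y'}\ell\Big\rangle^{-7/2}\varphi_1(y-z)\varphi_1(y'-z'),
\end{equation}
where the sum is over the cells with $|y-z|,|y'-z'|\leq C\Lambda\ell$. All regions used below lie within distance $C_\Lambda L$ of $y$ or $y'$. By Lemma \ref{lem:sum}, the errors $O(L^{-d}\cE)$ therefore add up to $O(C_\Lambda L^{-d}\cW)$, and we do not display them.

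Let $\bar\phi_Y$ be the average of $\phi_x$ over $x\in y+\{0,\ldots,L/2-1\}^d$. It is supported in $Y$, is $O(L^{-d/2})$, and has total mass comparable to $L^{d/2}$. For the atom $g:=\bar\phi_Y-\bar\phi_Z$, Jensen's inequality gives
\[
o_{YZ}\leq C\big(o_{YY}+o_{ZZ}+|g\rangle\langle g|\big),\qquad|g\rangle\langle g|\leq Co_{YZ}.
\]
The same holds with primes. Apply Lemma \ref{lem:fam}(3) with the first inequality in each factor successively, and then with the second inequality in the mixed term. We obtain
\begin{multline*}
\no{X_{YZ}X_{Y'Z'}}\ \leq\ C\,\no{(X_{YY}+X_{ZZ})X_{Y'Z'}}+C\,\no{X_{YZ}(X_{Y'Y'}+X_{Z'Z'})}\\
+C\,\Gamma_{(Y,Y')}(\bg,\bg),\qquad\bg:=g\otimes g'.
\end{multline*}
Each term on the first line of the right side is independent of one of the four cells. Sum over that cell, using Peetre's inequality and $L^d\sum_{x\in L\Z^d}\varphi_1(x)\langle x/\ell\rangle^{7/2}\leq C$. These terms contribute at most $C\cV$ to \eqref{eq:cells}.

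For the last term, telescope along a lattice path from $z$ to $y$. This writes $g=\sum_{x,j}\vartheta_{x,j}f_{x,j}$, with $|x-y|\leq C_\Lambda L$ and $|\vartheta_{x,j}|\leq C_\Lambda L^{-d}$. By the Cauchy-Schwarz inequality,
\[
\|F_{(Y,Y')}(\bg)\psi\|^2\leq C_\Lambda L^{-2d}\sum_{\bj}\ \sum_{|\bx-(y,y')|\leq C_\Lambda L}\|F_{(Y,Y')}(\ff_{\bx,\bj})\psi\|^2.
\]
By Lemma \ref{lem:atoms}(2), replace the left side by $\langle\psi,\Gamma_{(Y,Y')}(\bg,\bg)\psi\rangle$, and $(Y,Y')$ on the right by $\bZ(\bx)$. In this range $\lambda\leq C_\Lambda w(\bx)$. The contribution to \eqref{eq:cells} is thus at most $C_\Lambda L^{-2d}\sum_{\bj,\bx}w(\bx)\|F_{\bZ(\bx)}(\ff_{\bx,\bj})\psi\|^2$. By Lemma \ref{lem:atoms}(2) again, this is $C_\Lambda\langle\psi,\Op(w)\psi\rangle$ up to an admissible error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mor}]
By \eqref{eq:comm} and Lemma \ref{lem:lower},
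\[
\cW_2\leq C\,\cV+C_\Lambda L^3[H,\ii\mathbb A]+C'_\Lambda L^{-1/2}\,\cW.
\]
The time integral of the commutator in a normalized state is at most $2\|\mathbb A\|\leq CN^2$. Proposition \ref{prop:reg} then gives
\[
\cK(\cW_2)\leq\big(C\Lambda^{-2}+C_\Lambda L^{-1/2}\big)\cK(\cW_2)+C_\Lambda L^3N^2.
\]
Choose first $\Lambda$ and then $L$ so that the bracket is at most $1/2$. Neither choice involves $N$ or $t_0$. As $\cK(\cW_2)$ is finite, the first term on the right can be absorbed. Let $t_0\to\infty$.
\end{proof}

\section{Asymptotic completeness based on Kato smoothness}\label{sec:ac}

\noindent\underline{\textbf{Assumption:}} $\Lambda$ and $L$ are now fixed as in Theorem \ref{thm:mor}, and $\varepsilon_0:=\ell^{-2}<1/5$. The sectors $N=0,1$ are trivial, so we fix $N\geq2$. In this Section constants may depend on $N$.

Let $\sF_N$ now denote the symmetric functions in $\ell^2(\X^N)$, that is, functions of multisets $\omega$ of $N$ sites. Identify $\sH_N$ with the symmetric functions of $N$ distinct sites, so that $J$ is the restriction map. On functions constant on columns, $J$ agrees with \eqref{def:wave} and takes values in the spin $S$ subspace. Let $\Theta$ be the indicator of the multisets having two particles at distance at most $1$. Let $\Pi$ project on the functions constant on columns with all momenta in $[-\frac12,\frac12]^d$. Then $\Pi$ commutes with $H_0$, and $H_0\geq1/5$ on $\ker\Pi$. Hence it suffices to prove the results for the model on $\X$.

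\begin{Lemma}\label{lem:free}
$\int_\R\|\Theta e^{-\ii tH_0}\Pi u\|^2dt\leq C\|u\|^2$. On $\operatorname{Ran}\Pi$, the operators $W_\pm$ exist, are isometric, and intertwine $H_0$ with $H$.
\end{Lemma}

\begin{proof}
For the estimate we may replace $\Theta$ by the indicator of $x_1-x_2=r$, with $r$ fixed. Fix also $\theta=(p_1+p_2)/2$ and the momenta of the other particles. In the variable $\xi=(p_1-p_2)/2$ the energy is a constant minus $4\sum\cos\theta_j\cos\xi_j$. Its Hessian is uniformly non-degenerate for $|\theta|_\infty,|\xi|_\infty\leq1$. With a smooth cutoff in $\xi$, stationary phase bounds the kernel in the $TT^*$ argument by $C\langle t-t'\rangle^{-d/2}$, which is integrable.

Likewise $\|\Theta e^{-\ii tH_0}u\|=O(|t|^{-d/2})$ for the dense set of $u\in\operatorname{Ran}\Pi$ with smooth Fourier transform. Since $HJ-JH_0=(HJ-JH_0)\Theta$, Cook's method gives existence. Since $0\leq1-J^*J\leq\Theta$, the limits are isometric.
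\end{proof}

Theorem \ref{thm:mor} controls collisions of singlets and not of particles. For this reason $J^*$ must be replaced by a better extension. It plays a role similar to that of Dyson's boson representation \cite{Dy}.

\begin{Lemma}\label{lem:ext}
There is a bounded, translation invariant operator $\cI:\sH_N\to\sF_N$ of finite range such that $J\cI=1$, and such that $M:=H_0\cI-\cI H$ satisfies $M=\Theta M$ and $M^*M\leq C\,\cW_2$.
\end{Lemma}

\begin{proof}
Let $\omega$ be a multiset. For each site $a$ of multiplicity $m\geq2$, choose a set $B_a$ of $m$ unoccupied sites. Take these sets mutually disjoint, within a graph distance $r_N$ of $a$, and covariant under translations. Replace the $m$ copies of $a$ by the signed measure
\[
\sum_{b\in B_a}\delta_{(B_a\setminus\{b\})\cup\{a\}}-(m-1)\delta_{B_a}.
\]
It has mass $1$, and its mean occupation is $m$ at $a$ and $0$ elsewhere. Doing so independently at every multiple site defines a signed measure $\mu_\omega$ on configurations. Put $(\cI\psi)(\omega):=\int\psi\,d\mu_\omega$. Clearly $J\cI=1$. If $\Theta(\omega)=0$, then neither $\omega$ nor its neighbors have a multiple site, and so $(M\psi)(\omega)=0$.

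Now fix $\omega$. Let $Q_1,Q_2,\ldots$ be the connected components of its $(r_N+2)$-neighborhood, and let $m_i\geq1$ be the number of its particles in $Q_i$. The number $(M\psi)(\omega)$ depends only on the restriction $\psi_\omega$ of $\psi$ to the configurations with $m_i$ particles in each $Q_i$. In the $m_i$-particle subspace of $\sH_{Q_i}$, the vectors with $k_{Q_i}\leq1$ are obtained by raising one-particle vectors. They are the functions $\omega'\mapsto\sum_{a\in\omega'}u_i(a)$. Suppose that
\[
\psi_\omega(\omega')=\prod_i\ \sum_{a\in\omega'\cap Q_i}u_i(a).
\]
At $\omega$ and its neighbors, $\cI\psi$ is given by the same formula, counted with multiplicities. Both $H_0$ and $H$ act on such a product by the Leibniz rule, replacing one $u_i$ by $hu_i$. For $H$ this holds because the terms $u_i(a)-u_i(b)$ with $a$ and $b$ both occupied cancel in pairs. Hence $(M\psi)(\omega)=0$.

By linearity $(M\psi)(\omega)=0$ whenever all $k_{Q_i}\leq1$ on $\psi_\omega$. By Lemma \ref{lem:inv}(2), in general
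\[
|(M\psi)(\omega)|^2\leq C\sum_i\|\one_{k_{Q_i}\geq2}\,\psi_\omega\|^2\leq C\sum_i\sum_{\ba\in Q_i^4}\|(P_\ba\psi)_\omega\|^2.
\]
The $Q_i$ have bounded diameter, and each configuration is involved for a bounded number of $\omega$. Summing over $\omega$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi\in E_{\varepsilon_0}(H)\sH_N$. By Theorem \ref{thm:mor} and Lemma \ref{lem:ext}, $t\mapsto M\psi_t$ is square integrable. We have
\[
\frac d{dt}\,\Pi e^{\ii tH_0}\cI\psi_t=\ii\,\Pi e^{\ii tH_0}\Theta M\psi_t.
\]
By the dual of the estimate in Lemma \ref{lem:free}, $\Pi e^{\ii tH_0}\cI\psi_t$ converges in norm to some $u_\pm\in\operatorname{Ran}\Pi$ as $t\to\pm\infty$. Since $\varepsilon_0<1/5$, we also have
\[
(1-\Pi)\cI\psi_t=\int_0^\infty e^{-sH_0}(1-\Pi)Me^{sH}\psi_t\,ds.
\]
Theorem \ref{thm:mor}, applied to $e^{sH}\psi$, bounds the $L^2(dt)$ norm of the integrand by $Ce^{-s(1/5-\varepsilon_0)}\|\psi\|$. So $(1-\Pi)\cI\psi_t$ is square integrable in $t$. Its derivative is bounded, hence it tends to $0$.

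Thus $\cI\psi_t-e^{-\ii tH_0}u_\pm\to0$. Applying $J$ gives $\psi=W_\pm u_\pm$. As $W_\pm$ is an isometric intertwiner on $\operatorname{Ran}\Pi$, it maps $E_{\varepsilon_0}(H_0)\sF_N$ into $E_{\varepsilon_0}(H)\sH_N$, and $u_\pm$ belongs to the former space. This proves unitarity in each sector. The energy $\varepsilon_0$ does not depend on $N$, so we may take the direct sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bound}]
The operators $H$, $H_0$, $\cI$, $J$ are translation invariant and of finite range, so their fibers are norm continuous in $p$. Suppose $H_N(p)\psi=E\psi$, with $\psi\neq0$ and $E<\varepsilon_0$. Let $\eta$ be real and continuous, with $\eta(E)=1$ and $\eta=0$ on $[\varepsilon_0,\infty)$. The operator inequality
\[
\int_{-t_0}^{t_0}\eta(H)e^{\ii tH}M^*Me^{-\ii tH}\eta(H)\,dt\leq C
\]
holds on almost every fiber, and hence on every fiber. Letting $t_0\to\infty$ gives $M(p)\psi=0$. So $\cI(p)\psi$ is a non-zero eigenvector of $H_0(p)$. It is constant on columns since $E<2d$. On such functions $H_0(p)$ is multiplication by a real-analytic function on a connected torus, and this function exceeds $\varepsilon_0$ somewhere. Its level set at $E$ therefore has measure zero, a contradiction.
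\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Many magnons with little energy.}\label{ex:many}
Let $0\neq f\in C_c^\infty(\R^d)$ be real. Starting from $\Omega$, rotate the spin at $x$ about the first axis by the angle $\eta R^{1-d/2}f(x/R)$. As $R\to\infty$ the mean energy stays $O(\eta^2)$, while the number of magnons concentrates around a multiple of $\eta^2R^2$. For small fixed $\eta$, most of the norm of this state lies in $E_{\varepsilon_0}(H)\sH$. So Theorem \ref{thm:main} covers arbitrarily many overlapping magnons.

\subsection{Bound states at high energy.}
Let $S=\frac12$ and $p=(\pi,\ldots,\pi)$. The Bloch vector $\sum_x(-1)^{x_1+\ldots+x_d}c_x^*c_{x+e_1}^*\Omega$ has energy $4d-2$, whereas two free magnons of total momentum $p$ have energy $4d$. This isolated eigenvalue persists for nearby $p$. So $W_\pm$ are not onto $\sH$.

\subsection{Low dimensions.}
For $d=1,2$, two magnons bind at arbitrarily small total momentum \cite{Wo}. In the proof above, the hypothesis $d\geq3$ is essential in Lemma \ref{lem:alpha}, and in the inequality $2+d/2>3$ behind \eqref{eq:comm}.

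\section{Appendix: The weight function}\label{app}

\begin{Lemma}\label{lem:alpha}
Let $d\geq3$ and $\alpha(y):=\langle y\rangle-\delta\langle y\rangle^{1/2}$, with $\delta>0$ small. Then
\[
\sum_{i,j}\partial_i\partial_j\alpha\;\bar v_iv_j=\lambda_1\sum_{i<j}|y_iv_j-y_jv_i|^2+\lambda_2|v|^2,\qquad v\in\C^d,
\]
where $\lambda_1\asymp\langle y\rangle^{-3}$ and $\lambda_2\asymp\langle y\rangle^{-3/2}$. The function $\lambda_3:=-\Delta^2\alpha$ is comparable to $\langle y\rangle^{-7/2}$ if $d=3$, and to $\langle y\rangle^{-3}$ if $d\geq4$. Each $\lambda_i$ is a symbol of the indicated order.
\end{Lemma}

\begin{proof}
With $\kappa:=1-\frac\delta2\langle y\rangle^{-1/2}$, differentiation gives
\begin{gather*}
\lambda_1=\kappa\langle y\rangle^{-3}-\tfrac\delta4\langle y\rangle^{-7/2},\qquad\lambda_2=\kappa\langle y\rangle^{-3}+\tfrac\delta4|y|^2\langle y\rangle^{-7/2},\\
\lambda_3=(d-1)(d-3)\langle y\rangle^{-3}+6(d-3)\langle y\rangle^{-5}+15\langle y\rangle^{-7}+\delta\Delta^2\langle y\rangle^{1/2}.
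\end{gather*}
The last term is $O(\delta\langle y\rangle^{-7/2})$, which settles $d\geq4$. For $d=3$ one has $\Delta^2\langle y\rangle^{1/2}\sim\frac9{16}|y|^{-7/2}$ at infinity. On a fixed ball, the term $15\langle y\rangle^{-7}$ dominates when $\delta$ is small.
\end{proof}

\end{document}
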